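# The strong converse fails for discrete memoryless networks, and their capacity is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finite-alphabet, stationary, memoryless network with one source, one destination and eight relays for which the strong converse is false. In this network one extra bit, sent once between two relays, increases the average-error capacity. Capacity is therefore discontinuous in the channel law. We also show that Fano's bound $C_\varepsilon\le C/(1-\varepsilon)$ is best possible over such networks for every $\varepsilon$. Finally, no algorithm can approximate the capacity of a 28-node network to within $1/20$ bit.

## 1. Introduction

### Model

We use the standard discrete memoryless network [1, 2]. Each node has finite input and output alphabets, and a fixed law $W(y_1,\dots,y_d\mid x_1,\dots,x_d)$ acts independently at each time. A node's input at time $t$ is a function of what it received before time $t$ and, for the source, of the message.

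All our networks have one source, one destination and a uniformly distributed message. The other nodes are relays. There are no cost or secrecy constraints.

Let $C_\varepsilon$ be the supremum of the rates achievable with average error at most $\varepsilon$ at all large blocklengths. The capacity is $C=\lim_{\varepsilon\downarrow0}C_\varepsilon$. The *strong converse* is the statement that $C_\varepsilon=C$ for all $\varepsilon\in(0,1)$. Shared randomness can be fixed without increasing the average error, so we consider deterministic codes.

Repeating a code independently turns the network into a point-to-point channel from message to estimate. Fano's inequality and Shannon's theorem for that channel give
$$C\le C_\varepsilon\le \frac{C}{1-\varepsilon}.\tag{1}$$

### What was known

**Strong converses.** The strong converse holds for point-to-point channels [3], degraded broadcast channels [4], multiple-access channels [5], and networks whose cut-set bound is tight [6]. Kosut and Kliewer [2] proved it for all broadcast channels and for two-user strong interference.

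Graves and Wong [7] sought a general replacement for Fano's inequality that avoids the factor $1/(1-\varepsilon)$. They stabilize information densities by conditioning on a variable with subexponentially many values. They note that this conditioning may create correlations that a multi-terminal model cannot realize. To my knowledge, the strong converse for general networks in the model above was open.

**Edge removal.** The edge removal problem [8] asks how much a small link can contribute to capacity. Kosut and Kliewer [2] proved that the exponentially strong converse is equivalent to continuity of capacity as an added link's rate vanishes. Under *maximal* error, even one bit can increase capacity [9]. Under average error, Noorzad, Langberg and Effros [10] showed that sublinear cooperation cannot increase the sum-capacity of a multiple-access channel. The general average-error case was open.

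**Computability.** Exact solvability of network coding instances is undecidable [11]. The capacity of channels *with memory* cannot be approximated algorithmically [12]. Agarwal [13] asked whether the latter is also true of memoryless networks, and whether they admit finite-letter capacity formulas.

### New results

**Theorem 1.** For every $\varepsilon\in(0,1)$ there are an explicit ten-node network and an integer $K$ such that
$$C\le K+\tfrac1{100},\qquad C_\varepsilon\ge K+\tfrac13 .$$
If one relay may send a single extra bit to another, once during the whole transmission, then rate $K+\frac13$ is achievable with zero error.

**Corollary 2.**

(a) All four edge removal properties of [2] fail for discrete memoryless networks under average error.

(b) For ten nodes and suitable fixed alphabets, $W\mapsto C(W)$ is not upper semicontinuous.

(c) For these alphabets there is no formula
$$C(W)=\sup\{\varrho:\ (W,\vartheta,\varrho)\in\mathcal F\text{ for some }\vartheta\in\Theta\}$$
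with $\Theta$ a compact metric space and $\mathcal F$ closed.

Part (c) covers every single-letter or finite-letter formula that maximizes over auxiliary variables of bounded cardinality, subject to Markov conditions and non-strict information inequalities.

**Theorem 3.** For every $\varepsilon\in(0,1)$, the supremum of $C_\varepsilon/C$ over networks with $C>0$ equals $1/(1-\varepsilon)$.

**Theorem 4.** No algorithm, given the rational transition matrix of a 28-node network, approximates $C$ to within $1/20$ bit. For every $\Lambda>1$ there is a $d$ such that no algorithm approximates the capacity of $d$-node networks to within a factor $\Lambda$.

### The idea

At each time the channel checks a few linear equations among the relays' inputs, as the verifier of a multi-prover game would. To be useful while passing these checks, the relays must evaluate a nonzero bilinear form on their past observations. One relay must then anticipate the last noise symbol on which that form depends, which causality forbids.

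However, linearly many useful forms can share the same last symbol. Guessing that one symbol correctly gains a linear number of message bits.

Lemma 5 uses the self-correction method of Blum, Luby and Rubinfeld [14]. We also use $\mathbb Z_4$-valued quadratic forms [15] and Post's encoding of Turing machines [16]. The facts we need about these are proved below.

## 2. The construction

A *stream* is a sequence of bits indexed by time. Bits are added in $\mathbb F_2$.

### The cell

Fix $\theta\in(0,\frac12]$. The channel generates five independent i.i.d. streams. The stream $z$ is Bernoulli($\theta$), and $a,b,r,s$ are fair.

A *cell* consists of eight relays. Three of them send streams, called $x,y,v$. Put
$$f=r+x,\qquad g=s+y,\qquad w=a+f .$$
At every time each relay also sends an *answer*, denoted by the relay's name. Relay $F$ sends two answers.

| Relay | Streams received | Stream sent | Answer |
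|---|---|---|---|
| $L$ | $z,\ s$ | $x$ | $L\in\mathbb F_2$ |
| $R$ | $a+z,\ b,\ r,\ s$ | $y$ | $R\in\mathbb F_2$ |
| $E$ | $a,\ b$ | | $E\in\mathbb F_2$ |
| $F$ | $f,\ g$ | $v$ | $F\in\mathbb F_2,\ F^*\in\mathbb Z_4$ |
| $P_1$ | $a+f,\ b$ | | $P_1\in\mathbb F_2$ |
| $P_2$ | $f,\ b+g$ | | $P_2\in\mathbb F_2$ |
| $G$ | $a,\ b+v$ | | $G\in\mathbb Z_4$ |
| $Q$ | $w$ | | $Q\in\mathbb Z_4$ |

The channel applies three tests to the current answers:
$$\text{(T1)}\ \ E+F=P_1+P_2,\qquad \text{(T2)}\ \ E+F=L+R,\qquad \text{(T3)}\ \ Q=2E+G+F^*\ \text{ in }\mathbb Z_4 .$$
Write $\rho=Q\bmod 2$.

The inputs $x_t,y_t$ are determined before the fresh bits $a_t,b_t,r_t,s_t$ are drawn. Hence, for every code,
$$\text{conditionally on }z,\text{ the streams }a,b,f,g\text{ are independent and uniform.}\tag{2}$$

### The network $\mathcal N_K$

Add a source and a destination. The source receives nothing and sends $(u_t,u'_t)\in\mathbb F_2^K\times\mathbb F_2$. The destination sends nothing. It receives $u'_t+w_t$ and
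$$Z_t=\begin{cases}(u_t,\rho_t)&\text{if all tests pass at time }t,\\ \perp&\text{otherwise.}\end{cases}$$
Every output at time $t$ is a fixed function of the inputs and the fresh noise at time $t$. So $\mathcal N_K$ is a discrete memoryless network with ten nodes.

## 3. A code that needs one lucky bit

Fix $m$. The relays send
$$x_t=z_{t-1},\qquad y_t=b_{t-1},\qquad v_t=\begin{cases}f_{2m+1-t}&m<t\le2m,\\0&\text{otherwise,}\end{cases}$$
with $x_1=y_1=0$. For $1\le j\le m$ put $d_j=2m+1-2j$ and
$$B_j(a,b)=\sum_{i=1}^m a_i\,b_{i+d_j}\in\mathbb F_2,\qquad Q_j(w)=\bar w_j+2\!\!\sum_{\substack{1\le i<i'\le m\\ i+i'=2j}}\!\!w_iw_{i'}\in\mathbb Z_4 .$$
Here the bar lifts a bit to $\{0,1\}\subset\mathbb Z_4$.

We have $B_j(a,v)=\sum_{i+i'=2j}a_if_{i'}$, with $i,i'$ ranging over $1,\dots,m$. Also $\overline{a_j+f_j}=\bar a_j+\bar f_j+2a_jf_j$. Therefore
$$Q_j(a+f)=Q_j(a)+Q_j(f)+2B_j(a,v).\tag{3}$$
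Shifting the summation index gives
$$B_j(z,b)+B_j(x,y)=z_m\,b_{m+d_j}.\tag{4}$$

The relays *play round $j$* by answering
$$\begin{aligned}
&E=B_j(a,b),&&F=B_j(f,g),&&F^*=Q_j(f),\\
&P_1=B_j(a+f,b),&&P_2=B_j(f,b+g),&&Q=Q_j(w),\\
&L=B_j(x,s),&&R=B_j(a+z,b)+B_j(r,g),&&G=Q_j(a)+2B_j(a,b+v).
\end{aligned}$$
Each relay can compute its answer. In particular, $R$ knows $g=s+y$. The answers use only symbols up to time $m+d_j=3m+1-2j$, so round $j$ can be played at any time $t\ge3m+1-j$.

Test (T1) passes by bilinearity, and (T3) passes by (3). Moreover
$$E+F+L+R=B_j(z,b)+B_j(x,y).$$
By (4), test (T2) passes **for every $j$** if $z_m=0$. In round $j$ we have $\rho=w_j$.

Take blocklength $n=3m$. Up to time $2m$ all answers are zero, which passes every test. At time $3m+1-j$ the relays play round $j$. If $z_m=0$, the destination obtains $u_1,\dots,u_n$ and $w_1,\dots,w_m$, and hence also $u'_1,\dots,u'_m$. Thus
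$$C_\theta(\mathcal N_K)\ge K+\tfrac13.\tag{5}$$

Suppose $L$ can tell $R$ the bit $z_m$ at some time in $(m,2m]$. Then $R$ adds $z_mb_{m+d_j}$ to its answer in round $j$, and the code has zero error.

## 4. The converse

Fix an arbitrary code and a time $t$. Regard the streams before time $t$ as vectors in $V=\mathbb F_2^{t-1}$, with standard basis $e_1,\dots,e_{t-1}$. Each answer at time $t$ is a function of the vectors that its relay received.

For a function $X$ on $V^2$ with values in $\mathbb F_2^l$, write
$$D_{h,k}X(a,b)=X(a,b)+X(a+h,b)+X(a,b+k)+X(a+h,b+k).$$

**Lemma 5.** Let $E,F,P_1,P_2:V^2\to\mathbb F_2^l$. Suppose that
$$E(a,b)+F(f,g)=P_1(a+f,b)+P_2(f,b+g)$$
fails with probability at most $\delta<1/12$ for uniform $(a,b,f,g)\in V^4$. Then there is a bilinear map $B$ such that both $X=E$ and $X=F$ satisfy:

(i) For every $h,k$, we have $\Pr_{a,b}[D_{h,k}X(a,b)\ne B(h,k)]\le4\delta$.

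(ii) There are functions $\phi_X,\psi_X$ with $X(a,b)=B(a,b)+\phi_X(a)+\psi_X(b)$ outside a set of density at most $4\delta$.

*Proof.* Fix $h,k$. Adding $h$ to both $a$ and $f$ preserves the arguments of $P_1$. Adding $k$ to both $b$ and $g$ preserves the arguments of $P_2$. Sum the test over the four resulting points, each of which is uniform. The $P_1$ and $P_2$ terms cancel, so
$$D_{h,k}E(a,b)=D_{h,k}F(f,g)$$
with probability at least $1-4\delta$.

The two sides are independent, so each takes some fixed value with probability at least $1-4\delta$. These two values coincide, because $(1-4\delta)^2>4\delta$. Call the common value $B(h,k)$. This gives (i).

Next,
$$D_{h+h',k}E(a,b)=D_{h,k}E(a,b)+D_{h',k}E(a+h,b).$$
Since $12\delta<1$, at some $(a,b)$ all three terms take the values prescribed by $B$. So $B$ is additive in $h$, and likewise in $k$.

Finally, by averaging, there is $(a_0,b_0)$ with $D_{h,k}X(a_0,b_0)=B(h,k)$ for all but a $4\delta$ fraction of $(h,k)$. Substituting $h=a+a_0$ and $k=b+b_0$ gives (ii). ∎

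We call $B$ the *type* of $X$. By (i), it is determined by $X$ alone.

The same test can be applied to any two relays whose pairs of received streams are independent and uniform. It requires two extra relays in the roles of $P_1,P_2$. We call this a *comparison* of the two relays.

In the next two lemmas, (T1) fails with probability at most $\delta<1/12$. By (2) and Lemma 5, the answers $E$ and $F$ then have a common type $B$.

**Lemma 6.** Suppose $B\ne0$, and let $\tau$ be the largest index with $B(e_\tau,\cdot)\neq0$. Let $q(z)$ be the probability that (T2) fails given $z$. Then, for every $z\in V$,
$$q(z)+q(z+e_\tau)\ge\tfrac12-16\delta .$$

*Proof.* Put $p=a+z$. Given $z$, the tuple $(p,b,r,s)$ is uniform. Run the cell twice with the same $(p,b,r,s)$, once with $z$ and once with $\tilde z=z+e_\tau$. Mark the second run with tildes, so that $\tilde a=a+e_\tau$.

Relay $R$ receives the same streams in both runs. Hence $\tilde g=g$ and $\tilde R=R$.

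Relay $L$ receives the same symbols before time $\tau$. Hence $\tilde x_i=x_i$ and $\tilde f_i=f_i$ for all $i\le\tau$. By the choice of $\tau$, it follows that $B(\tilde f,g)=B(f,g)$.

By (2), except with probability $q(z)+q(\tilde z)+16\delta$, both runs pass (T2) and satisfy Lemma 5(ii) for $E$ and $F$. Adding the two instances of (T2) then gives
$$B(e_\tau,b)=\phi_E(a)+\phi_E(\tilde a)+\phi_F(f)+\phi_F(\tilde f)+L+\tilde L .$$
The right side is a function of $(p,r,s)$. The left side is a fair bit independent of $(p,r,s)$. So the equation holds with probability exactly $\frac12$. ∎

Put $\pi=\min\{\Pr(\rho=0),\Pr(\rho=1)\}$.

**Lemma 7.** If $B=0$ and (T3) fails with probability at most $\delta$, then $\pi\le20\delta$.

*Proof.* Put $c=b+v$. Since $v$ is a function of $(f,g)$, the tuple $(a,c,f,g)$ is uniform. With probability at least $1-5\delta$,
$$Q(a+f)=2\phi_E(a)+2\psi_E\big(c+v(f,g)\big)+G(a,c)+F^*(f,g).$$
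Fix $(c,g)$ so that this probability bound persists. Then there are functions $\Phi,\Psi:V\to\mathbb Z_4$ with $Q(a+f)=\Phi(a)+\Psi(f)$ for all but a $5\delta$ fraction of $(a,f)$.

Let $h$ be uniform. Take the alternating sum over the points $(a,f)$, $(a+h,f)$, $(a+h,f+h)$, $(a,f+h)$. With probability at least $1-20\delta$ we obtain
$$2Q(w)-2Q(w+h)=0\quad\text{in }\mathbb Z_4,$$
that is, $\rho(w)=\rho(w+h)$. The vectors $w$ and $w+h$ are independent and uniform. So $\pi\le2\pi(1-\pi)\le20\delta$. ∎

Call a system of relays and tests containing a cell *$A$-rigid* if $\pi\le A\delta$ for every code and every time, where $\delta$ is the probability that some test fails at that time.

**Lemma 8.** The cell is $(10/\theta)$-rigid.

*Proof.* If $\delta\ge1/12$, then $\pi\le\frac12\le6\delta$. Otherwise the type $B$ exists. If $B=0$, apply Lemma 7.

If $B\ne0$, condition on all coordinates of $z$ except $z_\tau$. Both values of $z_\tau$ have probability at least $\theta$, so Lemma 6 gives $\delta\ge\theta(\frac12-16\delta)$. Hence $\delta\ge\theta/18$, and $\pi\le\frac12\le9\delta/\theta$. ∎

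**Lemma 9.** If $\mathcal N_K$ is built on an $A$-rigid system with $A\ge1$, then $C\le K+4A/K$.

*Proof.* The stream $w$ is uniform and independent of the message. So the stream $u'+w$ is independent of the message. The mutual information between the message and the destination's observations is therefore at most $\sum_tH(Z_t)$.

The binary entropy satisfies $h_2(p)\le2\sqrt p$. Thus, at each time,
$$H(Z_t)\le h_2(\delta)+(1-\delta)K+h_2(\pi)\le K+4\sqrt{A\delta}-K\delta\le K+\frac{4A}K .$$
Fano's inequality completes the proof. ∎

**Proof of Theorem 1.** Take $\theta=\min\{\varepsilon,\frac12\}$ and $K=\lceil4000/\theta\rceil$. Lemmas 8 and 9 give $C\le K+\frac1{100}$. The other two claims were proved in Section 3. ∎

**Proof of Corollary 2.**

(a) The weakest property in [2] says that an added link carrying a bounded total number of bits does not change capacity. The link is accessible to all nodes, and its bits are evenly spaced in time. With two bits, the first crosses at time $\lceil3m/2\rceil$. For large $m$ it can carry $z_m$ from $L$ to $R$ before time $2m$, which raises the capacity to at least $K+\frac13$.

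(b) Let $W_\lambda$ be $\mathcal N_K$ with an added binary erasure channel from $L$ to $R$ that delivers its input with probability $\lambda$. Then $C(W_0)\le K+\frac1{100}$. For $\lambda>0$, relay $L$ repeats $z_m$ throughout $(m,2m]$, and the error probability is at most $(1-\lambda)^m$. So $C(W_\lambda)\ge K+\frac13$ for every $\lambda>0$.

(c) Such a formula would give points $(W_{1/i},\vartheta_i,\varrho_i)\in\mathcal F$ with $\varrho_i\ge K+\frac14$ and $\varrho_i$ bounded. A limit point would give $C(W_0)\ge K+\frac14$, a contradiction. ∎

## 5. Fano's bound is best possible

We prove Theorem 3. The upper bound is (1).

**The network.** Choose an integer $\kappa$ and $\theta\in(0,\frac12]$ with $(1-\theta)^\kappa=1-\varepsilon$. Fix a positive integer $\ell$, and let $N$ be a large multiple of $\kappa\ell$.

Generate independent Bernoulli($\theta$) streams $z^1,\dots,z^\kappa$. Take $N$ cells, and let each $z^i$ serve as the stream $z$ of $N/\kappa$ of them. Each cell has its own independent fair streams. For every pair of cells, add a comparison of their relays $E$.

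Divide the cells into $\ell$ groups of size $N/\ell$. At each time the source sends one bit $u'$ per cell and the index of a group. The destination receives $u'+w$ for every cell. It also receives $Z_t$, which lists the bits $\rho$ of the selected group if all tests in the network pass, and equals $\perp$ otherwise.

**Achievability.** All cells use the code of Section 3. After time $2m$ they play rounds $m,m-1,\dots,1$ a total of $\ell$ times, and the source selects each group in turn. The new comparisons pass because all cells use the same $B_j$.

With probability $1-\varepsilon$ we have $z^1_m=\dots=z^\kappa_m=0$. In that case $Nm$ bits arrive in $(\ell+2)m$ steps. Hence
$$C_\varepsilon\ge N/(\ell+2).\tag{6}$$

**Converse.** As in Lemma 9, it suffices to bound $H(Z_t)$. We show that, as $N\to\infty$,
$$H(Z_t)\le(1-\varepsilon)N/\ell+o(N),\tag{7}$$
uniformly over codes and times.

Let $P$ be the probability that all tests pass at time $t$, and let $\rho^i$ be the bit $\rho$ of cell $i$. Then
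$$H(Z_t)\le1+PN/\ell,\qquad H(Z_t)\le1+\log_2\ell+\sum_{i=1}^NH(\rho^i).\tag{8}$$
By the first bound, we may assume $P>1-\varepsilon$.

Put $\delta=N^{-1/2}$, and take $N$ large enough that $\delta\le1/64$. Call a test other than (T2) *bad* if it fails with probability greater than $\delta$. Every test other than (T2) depends only on the streams $a,b,f,g$ of one or two cells. These streams are independent across cells, by the argument for (2).

Choose a maximal family of bad tests that involve pairwise disjoint sets of cells. If it has $S$ members, then $1-\varepsilon<(1-\delta)^S$, so $S=O(\sqrt N)$. Discard the at most $2S$ cells involved. No test among the remaining cells is bad. By Lemma 5, all their relays $E$ and $F$ have one common type $B$.

*Case $B=0$.* Lemma 7 gives
$$\sum_iH(\rho^i)\le2S+2N\sqrt{20\delta}=o(N).$$
So (7) follows from the second bound in (8).

*Case $B\ne0$.* All remaining cells have the same index $\tau$ in Lemma 6. Condition on all symbols of $z^1,\dots,z^\kappa$ at times other than $\tau$. For $c\in\mathbb F_2^\kappa$, let $P(c)$ be the probability that all tests pass when the symbols at time $\tau$ equal $c$.

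Given the $z$-streams, the tests (T2) of different cells are independent. If $c\ne c'$, at least $N/\kappa-2S$ remaining cells use a stream on which $c$ and $c'$ differ. For each such cell, the two failure probabilities satisfy $q+q'\ge\frac14$ by Lemma 6, so $(1-q)(1-q')\le e^{-1/4}$. Therefore
$$P(c)P(c')\le\eta^2,\qquad\text{where }\eta=e^{-(N/\kappa-2S)/8}.$$

Thus at most one $c$ has $P(c)>\eta$. Every $c$ has probability at most $(1-\theta)^\kappa=1-\varepsilon$. So $P\le1-\varepsilon+\eta$, and (7) follows from the first bound in (8).

By (1) and (6), $C>0$. By (6) and (7),
$$\liminf_{N\to\infty}\frac{C_\varepsilon}C\ge\frac{\ell}{\ell+2}\cdot\frac1{1-\varepsilon}.$$
Letting $\ell\to\infty$ proves Theorem 3. ∎

## 6. Capacity is uncomputable

We attach to the cell a device that can cancel the boundary term in (4) exactly when a given Turing machine uses bounded space.

### 6.1 An undecidable problem

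An *instance* consists of a word $\omega$ over $\{1,2\}$ and finitely many relations $\alpha=\beta$ between nonempty words. Let $[\omega]$ be the set of words obtainable from $\omega$ by repeatedly replacing one side of a relation by the other.

**Lemma 10.** It is undecidable whether $[\omega]$ is finite.

*Proof.* Take a deterministic Turing machine with a one-way infinite tape. Write a configuration as a tape word followed by an end marker $\dashv$, with the state placed just before the scanned symbol. Following Post [16], use three kinds of rules:

- $q\,c\to c'\,q'$ for a right move;
- $c''q\,c\to q'c''c'$ for a left move, for each tape symbol $c''$;
- $q\dashv\ \to q\,\square\dashv$ to add a blank cell.

Applied in either direction, a rule takes configurations to configurations. At most one rule applies forwards to a given configuration, so two configurations are equivalent exactly when their forward orbits meet. No forward step shortens the word. Hence the class of the initial configuration is finite exactly when the machine uses bounded space.

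This property is undecidable. A machine that simulates another while counting its steps uses bounded space exactly when the simulated machine halts.

Finally, encode the $i$th letter as the word $1\,2^i\,1$. One encoded word can occur inside another only at letter boundaries, so the encoding preserves equivalence classes. ∎

For maps $M_1,M_2$ and a word $\alpha=\sigma_1\cdots\sigma_l$, write $M_\alpha=M_{\sigma_1}\circ\cdots\circ M_{\sigma_l}$.

**Lemma 11.** If $[\omega]$ is finite, there are strictly lower triangular matrices $M_1,M_2$ over $\mathbb F_2$ that satisfy all the relations and have $M_\omega\ne0$.

*Proof.* Take as a basis the equivalence classes of the suffixes of words in $[\omega]$, including the empty suffix. Let $M_\sigma$ send $[\alpha]$ to $[\sigma\alpha]$ if that class is in the basis, and to $0$ otherwise.

If $[\sigma\alpha]$ is in the basis, then so is $[\alpha]$. Consequently every word acts by the same rule as a letter does, and the relations hold. Also $M_\omega[\emptyset]=[\omega]\neq0$.

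Each basis class is finite, and prepending a letter increases the maximal length of its words. Ordering the basis by this length makes both matrices strictly lower triangular. ∎

### 6.2 The extended cell

Let $\mathcal A$ consist of the empty word $\emptyset$, the two letters, and all prefixes of $\omega$ and of the words in the relations. Below, $\sigma$ ranges over $\{1,2\}$.

Start with a cell with $\theta=\frac12$. Add independent fair streams $r',s',\xi,\zeta,r^1,r^2,s^1,s^2$, and make the following changes.

- Relays $L$ and $R$ also receive $r',s'$. They send extra streams $x'$ and $y'$ respectively.
- A new relay $J$ receives $f'=r'+x'$ and $g'=s'+y'$.
- A new relay $L'$ receives $\xi,s^1,s^2$ and sends streams $x^1,x^2$.
- A new relay $R'$ receives $\zeta,r^1,r^2$ and sends streams $y^1,y^2$.
- Five new relays receive pairs of streams: $E_0$ receives $(\xi,\zeta)$, $E_\sigma$ receives $(r^\sigma+x^\sigma,\zeta)$, and $\bar E_\sigma$ receives $(\xi,s^\sigma+y^\sigma)$.

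Relay $J$ and these five relays answer with vectors in $\mathbb F_2^{\mathcal A}$, whose coordinates we write as superscripts. As in (2), each of the five pairs of streams is uniform and independent of the uniform pair $(f',g')$. Add a comparison of each of the five relays with $J$.

Keep (T1) and (T3). Replace (T2), and add three families of tests:
$$\begin{aligned}
&\text{(T2}'\text{)}&&E+F+J^\omega=L+R,\\
&\text{(T4)}&&E_\sigma^\alpha+E_0^{\alpha\sigma}=R'^{\,\alpha\sigma}&&\text{whenever }\alpha\sigma\in\mathcal A,\\
&\text{(T5)}&&\bar E_\sigma^\emptyset+E_0^\sigma=L'^{\,\sigma}&&\text{for }\sigma=1,2,\\
&\text{(T6)}&&J^\alpha=J^\beta&&\text{for each relation }\alpha=\beta .
\end{aligned}$$
The right sides of (T4) and (T5) are answer bits of $R'$ and $L'$.

There are $8+3+5+10=26$ relays. So the network $\mathcal N_K$ built on this system has 28 nodes. Its transition probabilities are dyadic rationals computable from the instance.

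### 6.3 Finite classes

**Lemma 12.** If $[\omega]$ is finite, then $C(\mathcal N_K)\ge K+\frac17$.

*Proof.* Let the matrices of Lemma 11 have size $D$. On $\mathbb F_2^D$ use the pairing $\langle\mu,\nu\rangle=\sum_i\mu_i\nu_{D+1-i}$. The adjoint $N_\sigma$ of $M_\sigma$ under this pairing is again strictly lower triangular. Choose $\mu,\nu$ with $\langle M_\omega\mu,\nu\rangle=1$.

Write $\xi[c]\in\mathbb F_2^D$ for the part of a stream $\xi$ in the time interval $(cD,(c+1)D]$. Relays $L'$ and $R'$ send
$$x^\sigma[c]=M_\sigma\xi[c],\qquad y^\sigma[c]=N_\sigma\zeta[c].$$
This is causal because the matrices are strictly lower triangular.

For any two completed blocks $c,c'$, consider the bilinear forms
$$\Gamma^\alpha(\xi,\zeta)=\langle M_\alpha\xi[c],\zeta[c']\rangle,\qquad\alpha\in\mathcal A .$$
Let $J,E_0,E_\sigma,\bar E_\sigma$ and the comparison relays evaluate these forms on the streams they received. Put $R'^{\,\alpha\sigma}=\Gamma^\alpha(r^\sigma,\zeta)$ and $L'^{\,\sigma}=\Gamma^\emptyset(\xi,s^\sigma)$. Then the five comparisons and (T4)–(T6) all pass.

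Now modify the code of Section 3. Let $m$ be a multiple of $2D$, and use only the rounds $j\le m/2$. Choose $m_j\in[m,m+D)$ so that $D$ divides $m_j+d_j$, and redefine
$$B_j(a,b)=\sum_{i=1}^{m_j}a_ib_{i+d_j}.$$
Since $2j\le m$, this leaves $B_j(a,v)$ unchanged, so (3) still holds. The right side of (4) becomes $z_{m_j}b_{m_j+d_j}$.

Relays $L$ and $R$ send
$$x'[m/D+1+i]=z_{m+i}\,\mu\quad(0\le i<D),\qquad y'[c']=b_{c'D}\,\nu\quad(c'\ge1),$$
and zeros elsewhere. Both streams are causal. In round $j$, take $c=m/D+1+m_j-m$ and $c'=(m_j+d_j)/D$. Then
$$\Gamma^\omega(x',y')=z_{m_j}b_{m_j+d_j}.$$

We have $J^\omega=\Gamma^\omega(x',y')+\Gamma^\omega(x',s')+\Gamma^\omega(r',g')$. Let $L$ add the second term to its answer, and let $R$ add the third. The first term cancels the boundary term, so (T2′) always passes.

All the required symbols arrive by time $T=3m+2D+D^2$. Answer zero until then, and play round $j$ at time $T+j$. No test ever fails. Besides $K$ bits per step, the destination obtains $m/2$ bits in $7m/2+O(1)$ steps. ∎

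### 6.4 Infinite classes

**Lemma 13.** If $[\omega]$ is infinite, the extended cell is $100$-rigid.

*Proof.* Fix a code and a time, and let $\delta$ be the probability that some test fails. We may assume $\delta<1/72$, since otherwise $\pi\le36\delta$.

By Lemma 5, the answers $J,E_0,E_\sigma,\bar E_\sigma$ have a common type $(\Gamma^\alpha)_{\alpha\in\mathcal A}$. By (T6) and Lemma 5(i), $\Gamma^\alpha=\Gamma^\beta$ for each relation $\alpha=\beta$.

*Step 1: extracting causal maps.* Fix $\sigma$. With probability at least $1-9\delta$, the tests (T4) pass and Lemma 5(ii) holds for $E_\sigma$ and $E_0$. Fix $r^1,r^2,s^1,s^2$ so that this bound persists. Then $x^\sigma$ is a strictly causal function of $\xi$. There are functions $\phi^\alpha,\psi^\alpha$ such that, for all but a $9\delta$ fraction of $(\xi,\zeta)$,
$$\Gamma^\alpha(x^\sigma(\xi),\zeta)+\Gamma^{\alpha\sigma}(\xi,\zeta)=\phi^\alpha(\xi)+\psi^\alpha(\zeta)\qquad\text{for all }\alpha\text{ with }\alpha\sigma\in\mathcal A .$$

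Fix $h$, and apply $D_{h,k}$ with $k$ uniform. With probability at least $1-36\delta>\frac12$ over $(\xi,k)$,
$$\Gamma^\alpha\big(x^\sigma(\xi+h)+x^\sigma(\xi),\,k\big)=\Gamma^{\alpha\sigma}(h,k)\qquad\text{for all such }\alpha .$$
So for some $\xi$ this holds for more than half of all $k$. Those $k$ form a subspace, so it holds for every $k$.

For this $\xi$, define $\hat M_\sigma h=x^\sigma(\xi+h)+x^\sigma(\xi)$. This gives a map $\hat M_\sigma:V\to V$, not necessarily linear, with
$$\Gamma^\alpha(\hat M_\sigma h,k)=\Gamma^{\alpha\sigma}(h,k)\qquad\text{for all }h,k\text{ and }\alpha\sigma\in\mathcal A.\tag{9}$$
If $h$ vanishes in its first $i$ coordinates, causality makes $\hat M_\sigma h$ vanish in its first $i+1$. Hence $\hat M_\alpha=0$ for every word $\alpha$ of length at least $\dim V$.

The same argument for (T5), with the two arguments exchanged, gives maps $\hat N_\sigma$ with
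$$\Gamma^\emptyset(h,\hat N_\sigma k)=\Gamma^\sigma(h,k)=\Gamma^\emptyset(\hat M_\sigma h,k).\tag{10}$$

*Step 2: $\Gamma^\omega=0$.* By (9) and induction, $\Gamma^\alpha(h,k)=\Gamma^\emptyset(\hat M_\alpha h,k)$ for all $\alpha\in\mathcal A$.

Let $\alpha=\beta$ be a relation, and let $\gamma,\gamma'$ be any words. Repeated use of (10) gives a vector $k'$, depending only on $\gamma$ and $k$, such that
$$\Gamma^\emptyset(\hat M_{\gamma\alpha\gamma'}h,k)=\Gamma^\alpha(\hat M_{\gamma'}h,k')=\Gamma^\beta(\hat M_{\gamma'}h,k')=\Gamma^\emptyset(\hat M_{\gamma\beta\gamma'}h,k).$$
So $\Gamma^\omega(h,k)=\Gamma^\emptyset(\hat M_{\omega'}h,k)$ for every $\omega'\in[\omega]$. An infinite class contains arbitrarily long words, and therefore $\Gamma^\omega=0$.

*Step 3: reduction to the original cell.* By Lemma 5(ii), $J^\omega=\phi(f')+\psi(g')$ except with probability $4\delta$. Thus, except with probability $5\delta$, tests (T1) and (T3) pass and
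$$E+F=\big(L+\phi(f')\big)+\big(R+\psi(g')\big).$$
Fix $r',s'$ so that this bound persists. This does not change $\pi$, because $w$ remains uniform. The two brackets are now legitimate answers of $L$ and $R$ in the original cell. Lemma 8 with $\theta=\frac12$ gives $\pi\le20\cdot5\delta$. ∎

### 6.5 Proof of Theorem 4

Take $K=40000$. If $[\omega]$ is finite, then $C\ge K+\frac17$ by Lemma 12. If it is infinite, then $C\le K+\frac1{100}$ by Lemmas 13 and 9. An approximation within $1/20$ would distinguish the two cases, contradicting Lemma 10.

For the multiplicative statement, take $N$ independent extended cells. The source sends one bit $u'$ per cell, and the destination receives every $u'+w$. The symbol $Z_t$ lists all $N$ bits $\rho$ if every test passes, and equals $\perp$ otherwise. This network has $26N+2$ nodes.

If $[\omega]$ is finite, the code of Lemma 12 gives $C\ge N/7$.

Suppose $[\omega]$ is infinite. Let $\delta_i$ be the failure probability of cell $i$ at time $t$, and put $\Delta=\sum_i\delta_i$. Independence, Lemma 13 and the Cauchy–Schwarz inequality give
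$$H(Z_t)\le1+\sum_iH(\rho^i)\prod_{i'\ne i}(1-\delta_{i'})\le1+20e^{1-\Delta}\sqrt{N\Delta}\le1+24\sqrt N .$$
As in Lemma 9, it follows that $C\le1+24\sqrt N$.

Choose $N$ with $N/7>\Lambda^2(1+24\sqrt N)$. An approximation within a factor $\Lambda$ would again decide whether $[\omega]$ is finite. ∎

## 7. Scope

In Theorem 1, conditioning on the single noise bit $z_m$ changes the achievable rate by a constant. So the conditioning step of the information-stabilization method [7] cannot be made free of cost in general networks, even when the conditioning variable is binary.

The networks here are purpose-built. They use channel noise, several relays, and the unit delay of the standard model. These results do not settle the strong converse for the three-node relay channel or the general interference channel. They also leave open edge removal and approximability of capacity for noiseless network coding.

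## References

1. A. El Gamal and Y.-H. Kim, *Network Information Theory*, Cambridge University Press, 2011.
2. O. Kosut and J. Kliewer, "Strong converses are just edge removal properties," arXiv:1706.08172.
3. J. Wolfowitz, "The coding of messages subject to chance errors," *Illinois J. Math.* 1 (1957).
4. R. Ahlswede, P. Gács and J. Körner, "Bounds on conditional probabilities with applications in multi-user communication," *Z. Wahrsch. Verw. Gebiete* 34 (1976).
5. G. Dueck, "The strong converse of the coding theorem for the multiple-access channel," *J. Combin. Inform. System Sci.* 6 (1981).
6. S. L. Fong and V. Y. F. Tan, "Strong converse theorems for discrete memoryless networks with tight cut-set bound," *Proc. IEEE ISIT*, 2017.
7. E. Graves and T. F. Wong, "Inducing information stability and applications thereof to obtaining information theoretic necessary conditions directly from operational requirements," arXiv preprint, June 2018.
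8. T. Ho, M. Effros and S. Jalali, "On equivalence between network topologies," *Proc. Allerton Conference*, 2010.
9. M. Langberg and M. Effros, "On the capacity advantage of a single bit," arXiv:1607.07024.
10. P. Noorzad, M. Langberg and M. Effros, "Negligible cooperation: contrasting the maximal- and average-error cases," arXiv:1911.10449.
11. C. T. Li, "Undecidability of network coding, conditional information inequalities, and conditional independence implication," arXiv:2205.11461.
12. D. Elkouss and D. Pérez-García, "Memory effects can make the transmission capability of a communication channel uncomputable," *Nature Communications* 9 (2018).
13. M. Agarwal, "Non-existence of certain kind of finite-letter mutual information characterization for a class of time-invariant Markoff channels," arXiv:1804.05977.
14. M. Blum, M. Luby and R. Rubinfeld, "Self-testing/correcting with applications to numerical problems," *J. Comput. System Sci.* 47 (1993).
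15. E. H. Brown, "Generalizations of the Kervaire invariant," *Ann. of Math.* 95 (1972).
16. E. L. Post, "Recursive unsolvability of a problem of Thue," *J. Symbolic Logic* 12 (1947).
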